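\documentclass[a4paper]{article}

\usepackage{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}

\title{An asynchronous combing of $\Out(F_n)$ via surgery paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cite{HV96}, Hatcher and Vogtmann used surgery to bound the Dehn functions of $\Aut(F_n)$ and $\Out(F_n)$ by an exponential. For mapping class groups of surfaces with boundary they obtained more, namely an asynchronously bounded combing.

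We construct asynchronously bounded combings of $\Aut(F_n)$ and $\Out(F_n)$ in every rank. The proof makes Hilion and Horbez's combing of surgery paths canonical, by fixing one order on all the surgeries of all spheres.

The same construction shows that, for a natural finite generating set, the Rips complexes of these groups are contractible at every scale.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a group with a finite symmetric generating set, and let $d$ be the word metric. A \emph{combing} of $\Gamma$ assigns to every $x\in\Gamma$ a sequence $\sigma_x:\mathbb{N}\to\Gamma$ that starts at $1$, moves by at most $1$ at each step, and is eventually constant equal to $x$. The \emph{length} of $\sigma_x$ is the time at which it becomes constant. The combing has \emph{asynchronous width at most $k$} if, whenever $d(x,y)\le 1$, there are nondecreasing surjections $\alpha,\beta:\mathbb{N}\to\mathbb{N}$ such that
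\[
d\big(\sigma_x(\alpha(t)),\sigma_y(\beta(t))\big)\le k\qquad\text{for all } t\in\mathbb{N}.
\]
The group is \emph{asynchronously combable} if it has a combing of finite asynchronous width. This does not depend on the generating set; see \cite{ECH92,Ger93,Bri93} for background.

Let $F=F_n$ be a free group of rank $n\ge 2$. Our main result is the following.

\begin{theo}\label{thm:combing}
The groups $\Aut(F_n)$ and $\Out(F_n)$ are asynchronously combable.
\end{theo}

More precisely, we work with the finite generating set $S$ of $\Aut(F_n)$ described in Section~\ref{sec:generators}, and with its image in $\Out(F_n)$. In topological terms, $S$ consists of the automorphisms that send a fixed system of $n$ spheres, dual to a basis, to a system that can be made disjoint from it. For these generators the asynchronous width is at most $1$, and the length of $\sigma_x$ is at most exponential in $d(1,x)$.

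For $r\ge 1$ and $V\subseteq\Gamma$, the \emph{Rips complex} $P_r(V)$ is the simplicial complex whose simplices are the nonempty subsets of $V$ of diameter at most $r$. We also prove the following theorem.

\begin{theo}\label{thm:rips}
Let $\Gamma$ be $\Aut(F_n)$ or $\Out(F_n)$, with the above generators. For every integer $r\ge 1$, the complex $P_r(\Gamma)$ is contractible, and so is $P_r(B)$ for every ball $B\subseteq\Gamma$.
\end{theo}

\bigskip

Mapping class groups are automatic by a theorem of Mosher \cite{Mos95}, whose normal forms come from surgery on arcs. For $n\ge 3$, the groups $\Aut(F_n)$ and $\Out(F_n)$ are not automatic, because their Dehn functions are exponential. The upper bound is due to Hatcher and Vogtmann \cite{HV96}. The lower bound is due to Bridson and Vogtmann for $n=3$ \cite{BV95}, and to Handel and Mosher in general \cite{HM13b}; see also \cite{BV12}. A combing of finite asynchronous width whose lines have length at most $f(d(1,x))$, with $f$ nondecreasing, fills loops of length $\ell$ with area $O(\ell f(\ell))$. So for $n\ge 3$, the exponential length of our combing cannot be improved.

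An exponential Dehn function does not rule out asynchronous combings. The paper \cite{HV96} is the closest earlier work: it contracts the spine of Outer space along surgery paths, and it produces an asynchronously bounded combing in the case of surfaces with boundary. As far as we know, whether $\Aut(F_n)$ and $\Out(F_n)$ have such a combing had remained open for all $n\ge 3$. The difference between the two settings is that the intersection points on an arc are linearly ordered, whereas the intersection circles on a sphere form a tree. One has to decide in which order its branches are cut.

Rips complexes of hyperbolic groups are contractible at all large scales \cite{Gro87}. Deciding which other groups have this property is delicate, see \cite{Zar22}; for $\mathbb{Z}^n$ with its standard generators it was only settled recently by Virk \cite{Vir25}. We know of no earlier result of this kind for $\Out(F_n)$ with $n\ge 3$. The closest is Hensel, Osajda and Przytycki's use of surgery to dismantle subgraphs of the sphere graph \cite{HOP14}, a graph which is not locally finite.

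\bigskip

Our starting point is the combing procedure in Hilion and Horbez's proof of the hyperbolicity of the sphere complex \cite[Section 4]{HH12}, itself modeled on Handel and Mosher's \cite{HM13a}. A surgery path issued from a sphere system restricts to any subsystem, by following the descendants of that subsystem. Conversely, a path issued from a subsystem can be extended to the whole system. Hence two neighboring systems always have \emph{some} pair of surgery paths that stay together. The extension depends on the neighbor, however, while a combing needs a single path that works for all neighbors at once.

We remove this dependence by ordering all possible surgeries in advance. A surgery is indexed by a segment in a fixed Cayley tree, together with the sphere on which it is performed. We order the segments by length, and break ties by inclusion of spheres. The descendants of a sphere at a given time then depend on that sphere alone, and not on the system that contains it. The point to check is that this order can be followed in every system (Proposition~\ref{prop:main}). We do so by reading the paths backwards, as sequences of Stallings folds \cite{Sta83}.

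Since all the paths are governed by one time parameter, an entire loop can be pushed to the origin at once. This gives a linear bound on filling length, as is expected of asynchronously combable groups, in the following sharp form.

\begin{cor}\label{cor:loops}
Let $\Gamma$ be as in Theorem~\ref{thm:rips}. Every edge loop of length $\ell$ based at $1$ can be contracted in $P_1(\Gamma)$, across one triangle at a time, through based loops of length at most $\ell+1$.
\end{cor}

We make no claim that our combing lines form a regular language. Thus we do not decide whether these groups are asynchronously automatic.

\bigskip

Section~\ref{sec:spheres} sets up a combinatorial model for spheres. The surgery paths are built in Section~\ref{sec:paths} and transferred to the groups in Section~\ref{sec:combing}. The three results above are proved in Section~\ref{sec:proofs}. Section~\ref{sec:other} extends them to stabilizers of free factors and of partial bases.

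\section{Sphere systems}\label{sec:spheres}

\subsection{Spheres as cuts}

Fix a basis $A$ of $F$, and let $T_0$ be its Cayley tree, on which $F$ acts from the left. For $X\subseteq F$, let $\delta X$ be the set of edges of $T_0$ with exactly one endpoint in $X$. We call $X$ a \emph{cut} if $\delta X$ is finite and nonempty, and we call the pair $\{X,X^c\}$ a \emph{wall}. Being a cut does not depend on the basis, so $\Aut(F)$ acts on the set of cuts.

Since $T_0$ is a tree, every finite nonempty set of edges is of the form $\delta X$ for exactly one wall. No nontrivial element of $F$ preserves such a set, so $F$ acts freely on walls.

For intuition, let $M$ be the connected sum of $n$ copies of $S^1\times S^2$, with a marked point. The lifts of the marked point are indexed by $F$, and a lift of a sphere of $M$ divides them into the two sides of a wall. In this way the systems defined below correspond to the simple sphere systems of \cite{Hat95,HV96}. Our proofs only use the combinatorial definitions.

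A \emph{pointed tree} is a simplicial tree $T$ with a free action of $F$ and a base vertex $*$, such that every edge separates two points of the orbit $F\cdot *$. Each of the two half-trees $T'$ bounded by an edge gives a cut $\{g\in F: g*\in T'\}$. We write $\cC(T)$ for the set of these cuts. Several edges may give the same wall.

\begin{de}
A \emph{simple system} is a set of the form $\cC(T)$, where $T$ is a pointed tree. It is a \emph{rose} if $T$ can be taken to be the Cayley tree of a basis, based at $1$. We set $R_0=\cC(T_0)$. Two roses are \emph{compatible} if some simple system contains both.
\end{de}

The group $\Aut(F)$ acts on simple systems, and $xR_0$ is the rose of the basis $x(A)$. The number of walls of a rose that separate $1$ from $g$ is the length of $g$ in the corresponding basis.

\begin{lemma}\label{lem:systems}
Let $T$ be a pointed tree.
\begin{enumerate}[(i)]
\item The system $\cC(T)$ contains the rose of the basis of $F=\pi_1(T/F,*)$ given by any maximal subtree of $T/F$.
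\item Let $\cS\subseteq\cC(T)$ be invariant under $F$ and under complementation, and assume that $\cS$ contains a rose. Then $\cS=\cC(T')$ for a pointed tree $T'$ whose edges correspond bijectively to the walls of $\cS$.
\end{enumerate}
In particular, the union of two compatible roses is a simple system.
\end{lemma}

\noindent\textit{Proof}: For (i), collapsing the lifts of the maximal subtree turns $T$ into the Cayley tree of that basis, and does not change the cuts given by the other edges.

For (ii), keep one orbit of edges for each orbit of walls of $\cS$, and collapse all other edges. As $F$ acts freely on walls, the edges of the resulting tree $T'$ are in bijection with the walls of $\cS$, and have trivial stabilizers. If $g$ fixes a vertex of $T'$, then the number of walls of $\cS$ separating $1$ from $g^k$ is bounded independently of $k$. Since $\cS$ contains a rose, this forces $g=1$. So the action is free.
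\hfill $\square$

\subsection{The generators}\label{sec:generators}

Let $S$ be the set of all $x\in\Aut(F)\smallsetminus\{1\}$ such that $xR_0$ is compatible with $R_0$. This set is symmetric. We have $x^{-1}y\in S\cup\{1\}$ if and only if $xR_0$ and $yR_0$ are compatible. That $S$ generates $\Aut(F)$ will follow from Section~\ref{sec:combing}.

\begin{lemma}
The set $S$ is finite.
\end{lemma}

\noindent\textit{Proof}: Let $X$ be a cut in a rose compatible with $R_0$. Suppose that $\delta X$ contains two edges with no common vertex. Choose an edge of $T_0$ lying strictly between them, and let $Y\in R_0$ be one of its sides. Then both $Y$ and $Y^c$ meet both $X$ and $X^c$. This is impossible for two cuts that come from a single tree.

So the edges of $\delta X$ meet pairwise, and therefore lie in the star of one vertex. This leaves finitely many orbits of cuts, hence finitely many roses compatible with $R_0$. Finally, an automorphism that fixes $R_0$ preserves word length, so it permutes $A\cup A^{-1}$. Thus each rose is of the form $xR_0$ for only finitely many $x$.
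\hfill $\square$

\subsection{Lifting outer automorphisms}

Let $p:\Aut(F)\to\Out(F)$ be the quotient map, and let $\overline{S}=p(S)\smallsetminus\{1\}$. The following lemma will reduce everything to the case of $\Aut(F)$.

\begin{lemma}\label{lem:section}
There is a map $s:\Out(F)\to\Aut(F)$ such that $p\circ s=\mathrm{id}$ and $s(1)=1$, and such that $s(\Phi)^{-1}s(\Psi)\in S\cup\{1\}$ whenever $\Phi^{-1}\Psi\in\overline{S}\cup\{1\}$.
\end{lemma}

\noindent\textit{Proof}: Fix three distinct points $\xi_1,\xi_2,\xi_3\in\partial F$ whose median in $T_0$ is the vertex $1$. For a cut $X$, let $\partial X\subseteq\partial F$ be its set of accumulation points, and put
\[
X^\natural=\{g\in F:\ \text{at least two of } g\xi_1,g\xi_2,g\xi_3 \text{ belong to }\partial X\}.
\]
For a system $\cS$, let $\cS^\natural=\{X^\natural:X\in\cS\}$.

Assume that $\cS=\cC(T)$ is a union of one or two roses. All its cuts are infinite, so all half-trees of $T$ are unbounded. Therefore $T$ is a pointed tree for any choice of base vertex. Let $m$ be the median of $\xi_1,\xi_2,\xi_3$ in $T$. The vertex $gm$ lies in a half-tree exactly when at least two of the $g\xi_i$ are ends of that half-tree. Hence $\cS^\natural$ is the system of the tree $T$ based at $m$.

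This has two consequences. First, if $R$ is the rose of a basis $B$, then $R^\natural$ is the rose of the basis $gBg^{-1}$, where $g$ is the median in the Cayley tree of $B$. Second, if $R$ and $R'$ are compatible, then so are $R^\natural$ and $R'^\natural$. Besides, we have $(gXg^{-1})^\natural=gX^\natural$, so $R^\natural$ does not change when an inner automorphism is applied to $R$.

Given $\Phi\in\Out(F)$, the rose $(xR_0)^\natural$ is thus the same for all representatives $x$ of $\Phi$, and it equals $s(\Phi)R_0$ for some representative $s(\Phi)$. As $R_0^\natural=R_0$, we may take $s(1)=1$. If $\Phi^{-1}\Psi\in\overline{S}\cup\{1\}$, then $\Phi$ and $\Psi$ have representatives $x$ and $y$ for which $xR_0$ and $yR_0$ are compatible. So $s(\Phi)R_0$ and $s(\Psi)R_0$ are compatible.
\hfill $\square$

\section{Ordered surgery paths}\label{sec:paths}

\subsection{Links and their order}

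\begin{de}
A \emph{link} is a pair $(\gamma,X)$, where $X$ is a cut and $\gamma$ is an unoriented segment of $T_0$ with at least two edges, such that the two endpoints of $\gamma$ lie outside $X$ and all its other vertices lie in $X$. It is a \emph{link of $\cS$} if $X\in\cS$.
\end{de}

Thus a link joins two edges of $\delta X$, its \emph{end edges}, with no other edge of $\delta X$ between them. A simple system has finitely many orbits of links.

Let $\Lambda_0$ be the set of all $F$-orbits of links. We order it as follows. The group $F$ acts freely on segments of $T_0$, with finitely many orbits of each length. Choose representatives $\gamma_1,\gamma_2,\dots$ of the orbits of segments with at least two edges, listed by nondecreasing length. Choose also an enumeration of $F$. For distinct $X,Y\subseteq F$, write $Y\prec X$ if the first element of their symmetric difference belongs to $X$. This is a total order, and it extends strict inclusion.

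Every orbit of links has a unique representative of the form $(\gamma_i,X)$. We compare two orbits first by the index $i$, and then by $\prec$. We only use the following two properties of this total order, in which links stand for their orbits.
\begin{enumerate}[(O1)]
\item If $\gamma'$ is shorter than $\gamma$, then $(\gamma',Y)<(\gamma,X)$.
\item If $(\gamma,X)$ and $(\gamma,Y)$ are links and $Y\subsetneq X$, then $(\gamma,Y)<(\gamma,X)$.
\end{enumerate}

It is convenient to add a largest element $\infty$, and to set $\Lambda=\Lambda_0\cup\{\infty\}$. An \emph{initial segment} is a subset $I\subseteq\Lambda$ that contains every element smaller than one of its elements. Initial segments will play the role of times.

\subsection{Descendants}

Let $X$ be a cut and let $I$ be an initial segment. Consider the equivalence relation on $\delta X$ generated by declaring the two end edges of $\gamma$ equivalent whenever $(\gamma,X)$ or $(\gamma,X^c)$ is a link whose orbit is in $I$. We call its classes the \emph{$I$-classes} of $\delta X$.

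\begin{de}
The \emph{descendants} of $X$ at time $I$ are the cuts $Y$ for which $\delta Y$ is an $I$-class of $\delta X$. For a simple system $\cS$, we denote by $\cS^I$ the set of all descendants of cuts of $\cS$ at time $I$.
\end{de}

The set $\cS^I$ only depends on which links of $\cS$ have their orbit in $I$. Moreover,
\begin{equation}\label{eq:basic}
\cS^{\emptyset}=R_0,\qquad \cS^{\Lambda_0}=\cS^{\Lambda}=\cS,\qquad R_0^I=R_0 .
\end{equation}
Indeed, the $\emptyset$-classes are single edges, and every edge of $T_0$ belongs to $\delta X$ for some $X\in\cS$ because the action on a pointed tree is free. The second equality holds because the segment spanned by any two edges of $\delta X$ is covered by a chain of links. The third holds because $R_0$ has no links.

Most importantly, descendants are defined one cut at a time, so that
\begin{equation}\label{eq:monotone}
\cS_1\subseteq\cS_2\quad\Longrightarrow\quad\cS_1^I\subseteq\cS_2^I .
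\end{equation}
This is the form taken here by the combing by collapse and by expansion of \cite{HH12}. It remains to see that $\cS^I$ is a system at all.

\begin{prop}\label{prop:main}
Let $\cS$ be a simple system.
\begin{enumerate}[(i)]
\item For every initial segment $I$, the set $\cS^I$ is a simple system.
\item If $I\subseteq J$ are initial segments and $J\smallsetminus I$ contains at most one orbit of links of $\cS$, then $\cS^I\cup\cS^J$ is a simple system.
\end{enumerate}
\end{prop}

\noindent\textit{Proof}: By Lemma~\ref{lem:systems}, we can write $\cS=\cC(T)$, where the edges of $T$ correspond bijectively to the walls of $\cS$. Let $f:T_0\to T$ be the equivariant map that sends $1$ to $*$ and each edge homeomorphically onto a geodesic. Subdivide $T_0$ so that $f$ becomes simplicial, and call the resulting edges \emph{small}. An edge $e$ of $T_0$ contains exactly one small edge for each wall $\{X,X^c\}$ of $\cS$ with $e\in\delta X$. We denote it by $e_X=e_{X^c}$.

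Let $U_I$ be the graph obtained from the subdivided tree by identifying $e_X$ with $e'_X$, compatibly with $f$, whenever $e$ and $e'$ lie in the same $I$-class of $\delta X$. The map $f$ factors through an equivariant simplicial map $U_I\to T$. In particular, $F$ acts freely on $U_I$.

We show that $U_I$ is a tree, by induction on the number of orbits of links of $\cS$ in $I$. When this number is zero, $U_I$ is the subdivided tree $T_0$. Assume that $U_I$ is a tree, and that $J\smallsetminus I$ contains exactly one orbit of links of $\cS$, represented by $(\gamma,X)$. Then $I$ contains all the smaller orbits of links of $\cS$. Let $e,e'$ be the end edges of $\gamma$. Let $c$ be the subpath of $\gamma$ that lies between $e_X$ and $e'_X$, and let $v\in e_X$ and $v'\in e'_X$ be its endpoints. Both $f(v)$ and $f(v')$ are the endpoint, on the side of $X$, of the edge of $T$ corresponding to $X$. So $f(c)$ is a closed path.

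\medskip

\noindent\textit{Claim: the vertices $v$ and $v'$ have the same image in $U_I$.}

\medskip

Consider two successive passages of $f(c)$ through one edge of $T$, and let $\{Y,Y^c\}$ be the wall of this edge. The passages take place in two distinct edges of $\gamma$, since $f$ is injective on each edge of $T_0$. Let $\gamma'\subseteq\gamma$ be the segment that has these two edges as end edges. Its other edges are contained in $c$, so they do not belong to $\delta Y$. After exchanging $Y$ and $Y^c$ if necessary, the pair $(\gamma',Y)$ is therefore a link of $\cS$.

If $\gamma'\neq\gamma$, then $(\gamma',Y)<(\gamma,X)$ by (O1). Suppose that $\gamma'=\gamma$. Travel along $e$, starting from the endpoint of $\gamma$. We cross $e_X$ before $e_Y$, because $e_Y$ lies in $c$. So the geodesic $f(e)$ first enters the half-tree of $X$, and then the half-tree of $Y$. It follows that $Y\subseteq X$. The inclusion is strict, as distinct edges of $T$ have distinct walls. Hence $(\gamma,Y)<(\gamma,X)$ by (O2).

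In both cases the orbit of $(\gamma',Y)$ is in $I$, so the two small edges under consideration are identified in $U_I$. By transitivity, any two small edges of $c$ with the same image in $T$ have the same image in $U_I$. Now $f(c)$ is a closed path in a tree, so it reduces to a point by repeatedly deleting an edge followed by its reverse. Each of these deletions can also be made in the image of $c$ in $U_I$. That image is therefore a closed path, which proves the claim.

\medskip

Let $\varepsilon$ and $\varepsilon'$ be the images of $e_X$ and $e'_X$ in $U_I$. The graph $U_J$ is obtained from $U_I$ by identifying them equivariantly. If $\varepsilon=\varepsilon'$, then $U_J=U_I$. Otherwise, by the claim, $\varepsilon$ and $\varepsilon'$ are two edges issued from a common vertex, with the same image in $T$. Their other endpoints are distinct because $U_I$ is a tree. These endpoints have the same image in $T$, on which $F$ acts freely, so they lie in distinct orbits. The same holds for $\varepsilon$ and $\varepsilon'$ themselves.

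Thus $U_I/F\to U_J/F$ folds two edges with a common origin and distinct terminal vertices, and such a fold is a homotopy equivalence. Since $U_J\to U_J/F$ is a connected covering with group $F$, it follows that $U_J$ is a tree. This completes the induction.

We now identify the cuts of $U_I$, based at the image of $1$. An edge of $U_I$ is given by a wall $\{X,X^c\}$ of $\cS$ and an $I$-class $P\subseteq\delta X$. The image in $U_I$ of an edge $e$ of $T_0$ crosses it once if $e\in P$, and does not cross it otherwise. So the cuts $Y$ that it defines satisfy $\delta Y=P$. Hence $U_I$ is a pointed tree and $\cC(U_I)=\cS^I$. This proves (i).

For (ii), there is nothing more to prove if $U_J=U_I$. Otherwise, let $\varepsilon,\varepsilon'$ be as above, and let $P,P'$ be the corresponding classes. Subdivide $\varepsilon$ and $\varepsilon'$ at their midpoints, and fold only the two halves that contain their common vertex, equivariantly. The argument above shows that we get a pointed tree $U$. The folded half defines the wall with edge set $P\cup P'$. The two remaining halves define the walls with edge sets $P$ and $P'$, and the edges in the other orbits are unaffected. So $\cC(U)=\cS^I\cup\cS^J$.
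\hfill $\square$

\bigskip

\noindent\textit{Remark}: In the last paragraph, the walls with edge sets $P$, $P'$ and $P\cup P'$ surround a trivalent vertex of $U$. In the manifold $M$, the third sphere is thus cut into the first two by a surgery along a disk. This is why we think of the sequence $(\cS^I)$, read as $I$ decreases, as a surgery path from $\cS$ to $R_0$. We do not need the disk to lie on a sphere of $R_0$.

\section{Combing}\label{sec:combing}

We now transfer these paths to the groups. Given a group $\Gamma$ and a finite symmetric subset $\Sigma\subseteq\Gamma$, we say that $x,y\in\Gamma$ are \emph{close} if $x^{-1}y\in\Sigma\cup\{1\}$.

\begin{de}\label{de:contraction}
An \emph{ordered contraction} of $(\Gamma,\Sigma)$ consists of a finite set $L(x)\subseteq\Lambda$ for each $x\in\Gamma$, and a map $h_I:\Gamma\to\Gamma$ for each initial segment $I$, such that
\begin{enumerate}[(i)]
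\item for all $x$ and $I$, we have $h_\emptyset(x)=1$, $h_\Lambda(x)=x$ and $h_I(1)=1$,
\item the element $h_I(x)$ only depends on $x$ and on $I\cap L(x)$,
\item if $x$ and $y$ are close, if $I\subseteq J$, and if $J\smallsetminus I$ contains at most one element of $L(x)\cup L(y)$, then $h_I(x)$ and $h_J(y)$ are close.
\end{enumerate}
\end{de}

Say that a subgroup $H\subseteq\Aut(F)$ is \emph{closed under surgery} if for every $x\in H$ and every initial segment $I$, there exists $y\in H$ such that $yR_0\subseteq(xR_0)^I$. The whole group $\Aut(F)$ is closed under surgery, by Proposition~\ref{prop:main} and Lemma~\ref{lem:systems}. For $x\in\Aut(F)$, we put
\[
\|x\|=\sum_{a\in A}|x^{-1}(a)|,
\]
where $|\cdot|$ is word length in the basis $A$.

\begin{prop}\label{prop:aut}
Let $H\subseteq\Aut(F)$ be closed under surgery. Then $(H,S\cap H)$ has an ordered contraction in which $L(x)$ has at most $1+\|x\|^2$ elements.
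\end{prop}

\noindent\textit{Proof}: Let $L(x)$ consist of $\infty$ and of the orbits of links of $xR_0$. Choose representatives $X_1,\dots,X_n$ for the orbits of walls of $xR_0$. The sum of the cardinalities of the sets $\delta X_i$ is the number of orbits of pairs made of an edge of $T_0$ and a wall of $xR_0$ that separates its endpoints. This is the total length of the elements of $A$ in the basis $x(A)$, which is $\|x\|$. A link is determined by a wall and two end edges, which gives the bound on $L(x)$.

For each simple system $\cS$ that contains a rose of the form $yR_0$ with $y\in H$, choose one such element $y=c(\cS)$. We choose $c(R_0)=1$. Define
\[
h_\Lambda(x)=x,\qquad h_I(x)=c\big((xR_0)^I\big)\quad\text{for } I\neq\Lambda .
\]
Property (i) follows from \eqref{eq:basic}. Property (ii) holds because $I\cap L(x)$ determines the system $(xR_0)^I$, and determines whether $I=\Lambda$. In all cases we have $h_I(x)R_0\subseteq(xR_0)^I$.

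Let $x,y,I,J$ be as in (iii). By Lemma~\ref{lem:systems}, the set $\cS=xR_0\cup yR_0$ is a simple system, and its orbits of links lie in $L(x)\cup L(y)$. By \eqref{eq:monotone},
\[
h_I(x)R_0\subseteq\cS^I\qquad\text{and}\qquad h_J(y)R_0\subseteq\cS^J .
\]
Proposition~\ref{prop:main} says that $\cS^I\cup\cS^J$ is a simple system. So these two roses are compatible, which means that $h_I(x)$ and $h_J(y)$ are close.
\hfill $\square$

\begin{cor}\label{cor:out}
The pair $(\Out(F),\overline{S})$ has an ordered contraction in which $L(\Phi)$ has at most $1+\|s(\Phi)\|^2$ elements.
\end{cor}

\noindent\textit{Proof}: Take the contraction of $\Aut(F)$ given by Proposition~\ref{prop:aut}. Use the sets $L(s(\Phi))$ and the maps $p\circ h_I\circ s$, where $s$ comes from Lemma~\ref{lem:section}. Both $p$ and $s$ send close elements to close elements and send $1$ to $1$, and $p\circ s=\mathrm{id}$. So the three properties are inherited.
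\hfill $\square$

\section{Proofs of the main results}\label{sec:proofs}

In this section, $(\Gamma,\Sigma)$ is any pair with an ordered contraction. For a finite set $V\subseteq\Gamma$, a \emph{schedule} for $V$ is a chain of initial segments
\[
\emptyset=I_0\subseteq I_1\subseteq\dots\subseteq I_m=\Lambda
\]
in which each difference $I_{j+1}\smallsetminus I_j$ contains at most one element of $\bigcup_{x\in V}L(x)$. Schedules exist because this union is finite.

For $x\in\Gamma$, list the elements of $L(x)$ as $\lambda_1<\dots<\lambda_k$. For $0\le t\le k$, let $\sigma_x(t)$ be the common value of $h_I(x)$ over all initial segments $I$ with $I\cap L(x)=\{\lambda_1,\dots,\lambda_t\}$. For $t>k$, let $\sigma_x(t)=x$. We have $\sigma_x(0)=1$ and $\sigma_x(k)=x$, and consecutive terms are close by property (iii) with $y=x$. In particular $\Sigma$ generates $\Gamma$. We write $d$ for the word metric.

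Property (iii) with $I=J$ shows that every $h_I$ is $1$-Lipschitz. Since $h_I$ fixes $1$, it maps each ball centered at $1$ into itself.

\bigskip

\noindent\textit{Proof of Theorem~\ref{thm:combing}}: Let $x,y\in\Gamma$ satisfy $d(x,y)\le 1$, and let $(I_j)_{0\le j\le m}$ be a schedule for $\{x,y\}$. For $j\le m$, let $\alpha(j)$ and $\beta(j)$ be the cardinalities of $I_j\cap L(x)$ and of $I_j\cap L(y)$. For $j>m$, let both functions increase by $1$ at each step. They start at $0$ and have increments $0$ or $1$, so they are nondecreasing surjections of $\mathbb{N}$.

For $j\le m$, we have
\[
\sigma_x(\alpha(j))=h_{I_j}(x)\qquad\text{and}\qquad\sigma_y(\beta(j))=h_{I_j}(y),
\]
and these elements are close. For $j>m$, the two sequences sit at $x$ and $y$. So the combing has asynchronous width at most $1$. By Proposition~\ref{prop:aut} and Corollary~\ref{cor:out}, this applies to $\Aut(F)$ and to $\Out(F)$.

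It remains to estimate the lengths. Let $K$ be the largest value of $|u(a)|$ for $u\in S$ and $a\in A$. For $x\in\Aut(F)$, we have $\|x\|\le nK^{d(1,x)}$. Hence $\sigma_x$ has length at most $1+n^2K^{2d(1,x)}$. The same bound holds in $\Out(F)$, because $s$ is $1$-Lipschitz and fixes $1$.
\hfill $\square$

\bigskip

\noindent\textit{Proof of Theorem~\ref{thm:rips}}: Let $B_N$ be the ball of radius $N$ centered at $1$. Let $(I_j)_{0\le j\le m}$ be a schedule for $B_{N+1}$, and write $h_j=h_{I_j}$. Each $h_j$ is $1$-Lipschitz and preserves $B_N$, so it defines a simplicial map from $P_r(B_N)$ to itself.

Let $x,y\in B_N$ satisfy $d(x,y)\le r$. As $r\ge 1$, there exists $x'\in B_{N+1}$ with $d(x,x')\le 1$ and $d(x',y)\le r-1$. Property (iii) gives
\[
d\big(h_j(x),h_{j+1}(y)\big)\le d\big(h_j(x),h_{j+1}(x')\big)+d\big(h_{j+1}(x'),h_{j+1}(y)\big)\le 1+(r-1)=r .
\]
So for every simplex $\tau$ of $P_r(B_N)$, the set $h_j(\tau)\cup h_{j+1}(\tau)$ is again a simplex. The maps $h_j$ and $h_{j+1}$ are thus contiguous, hence homotopic. Since $h_0$ is constant and $h_m$ is the identity, the complex $P_r(B_N)$ is contractible. Every other ball is a translate of some $B_N$.

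Every compact subset of $P_r(\Gamma)$ lies in some $P_r(B_N)$. So all homotopy groups of $P_r(\Gamma)$ vanish, and $P_r(\Gamma)$ is contractible.
\hfill $\square$

\bigskip

\noindent\textit{Proof of Corollary~\ref{cor:loops}}: Let $1=x_0,x_1,\dots,x_\ell=1$ be the vertices of the loop, and let $(I_j)$ be a schedule for this set. We allow consecutive vertices of a loop to be equal, and triangles to be degenerate. The images of the loop under the maps $h_j=h_{I_j}$ are based loops of length $\ell$. For $j=m$ we get the given loop, and for $j=0$ a constant one.

We pass from the image under $h_{j+1}$ to the image under $h_j$ by changing one vertex at a time. Suppose that $u=h_{j+1}(x_i)$ is to be replaced by $u'=h_j(x_i)$. Its current neighbors $v$ and $w$ are images of $x_{i-1}$ and $x_{i+1}$ under $h_j$ or $h_{j+1}$. By property (iii), both $\{u,u',w\}$ and $\{v,u,u'\}$ have diameter at most $1$. Crossing these two triangles in turn replaces $v,u,w$ by $v,u,u',w$, and then by $v,u',w$. The length never exceeds $\ell+1$.
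\hfill $\square$

\section{Other groups}\label{sec:other}

Sections~\ref{sec:combing} and~\ref{sec:proofs} apply to every subgroup $H\subseteq\Aut(F)$ that is closed under surgery, equipped with its own word metric. We give two families of examples. Stabilizers of free factors are distorted in general \cite{HM13b}, so their geometry is not inherited from the ambient group.

\begin{theo}
Let $A'\subseteq A$, and let $F'$ be the free factor generated by $A'$. Let $H$ be either the group of automorphisms of $F$ that preserve $F'$, or the group of automorphisms that fix $F'$ pointwise. Then $S\cap H$ generates $H$. For this generating set, $H$ has a combing of asynchronous width at most $1$, and $P_r(H)$ is contractible for every integer $r\ge 1$.
\end{theo}

\noindent\textit{Proof}: It is enough to show that $H$ is closed under surgery. Let $x\in H$, and let $I$ be an initial segment. We use the notation of the proof of Proposition~\ref{prop:main}, with $\cS=xR_0$ and with $T$ the Cayley tree of the basis $x(A)$.

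Let $T'_0\subseteq T_0$ and $T'\subseteq T$ be the subtrees spanned by $F'$. They are the Cayley trees of the bases $A'$ and $x(A')$ of $F'$. We have $f(T'_0)\subseteq T'$, and $gT'$ is disjoint from $T'$ for all $g\notin F'$. Let $U'$ be the image of $T'_0$ in $U_I$. This is an $F'$-invariant subtree that contains the base vertex. As it maps into $T'$, it is disjoint from $gU'$ for all $g\notin F'$. So $U'/F'$ embeds in $U_I/F$ as a connected subgraph that contains the base point and has fundamental group $F'$.

Extend a maximal subtree of $U'/F'$ to a maximal subtree of $U_I/F$. The corresponding basis $B$ of $F$ contains a basis $B'$ of $F'$, and the rose of $B$ is contained in $\cS^I$ by Lemma~\ref{lem:systems}. Any automorphism $y$ with $y(A)=B$ and $y(A')=B'$ preserves $F'$ and satisfies $yR_0\subseteq\cS^I$. This settles the first case.

If $x$ fixes $F'$ pointwise, then $f$ maps $T'_0$ isomorphically onto $T'$. So $U'$ is a copy of $T'_0$, and we may take $B'=A'$. We can then choose $y$ to be the identity on $A'$.
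\hfill $\square$

\end{document}
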